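# Explicit capacity-achieving codes against linear-time, linear-space channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guruswami and Smith constructed explicit binary codes of rate $1-H(p)-\varepsilon$ that correct $pn$ additive errors with failure probability $\exp(-\Omega(n/\log^2 n))$. Shaltiel and Silbak obtained the same rate, for $p<1/4$, against one-pass channels with $n^{c}$ bits of memory, where $c>0$ is small. We achieve this rate, with failure probability $2^{-\Omega(n)}$, against channels that have $\Omega(n)$ bits of memory and make $kn$ adaptive random-access reads, for any fixed $k$. Decoding is unique for $p<1/4$, and for all $p<1/2$ if the errors are additive. Otherwise the list has size at most $(1-2p)^{-2}$, independently of $\varepsilon$. The construction is explicit and unconditional, and uses no shared randomness.

## 1. Introduction

A *stochastic code* has a randomized encoder whose coins are known neither to the channel nor to the decoder. It is *explicit* if encoding and decoding are uniform polynomial-time algorithms, with no advice and no random preprocessing.

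**Definition.** A *$(T,S)$-channel* is a layered branching program with at most $T$ steps and at most $2^S$ states per layer. It has read-only access to the codeword $x$. At each step the current state names a position $j$. The program reads $x_j$, chooses its next state, and may *mark* $j$. The received word $y$ is $x$ with the marked positions flipped. A run is *$p$-bounded* if it marks at most $pn$ positions and marks none twice.

The program may depend arbitrarily on the code and the message. Randomized channels are handled by fixing their coins. Additive (oblivious) errors are $(n,0)$-channels. A space-$S$ channel making $k$ passes, in any orders, is a $(kn,S)$-channel.

Put $L=1$ if $p<1/4$, and $L=\lfloor(1-2p)^{-2}\rfloor$ if $1/4\le p<1/2$.

**Theorem.** *For every $p\in(0,1/2)$, $\varepsilon>0$ and integer $k\ge1$ there is $\delta>0$ such that the following holds for all large $n$. There is an explicit binary stochastic code of length $n$ and rate at least $1-H(p)-\varepsilon$, whose decoder is deterministic and outputs at most $L$ messages, such that for every message $m$:*

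**(a)** *For every $(kn,\delta n)$-channel,*
$$\Pr[\text{the run is $p$-bounded and } m\notin \mathrm{Dec}(y)]\le 2^{-\delta n}.$$

**(b)** *If $y$ is obtained by flipping a fixed set of at most $pn$ positions, then $\Pr[\mathrm{Dec}(y)\ne\{m\}]\le2^{-\delta n}$.*

### Previous results

To my knowledge, the best explicit, unconditional codes of rate $1-H(p)-\varepsilon$ for additive and space-bounded channels were the following.

| Source | Channel | Decoding |
|---|---|---|
| Guruswami–Smith [GS] | additive | unique, failure $\exp(-\Omega(n/\log^2n))$ |
| Shaltiel–Silbak [SS16] | one pass, space $O(\log n)$ | list size $\mathrm{poly}(1/\varepsilon)$ |
| Kopparty–Shaltiel–Silbak [KSS] | one pass in any order, space $n^{\Omega(1)}$ (or $n/\mathrm{polylog}\,n$ for small $p$) | list size $\mathrm{poly}(1/\varepsilon)$ |
| Shaltiel–Silbak [SS21] | one pass, space $n^{c}$ for some $c=c(p)>0$ | unique for $p<1/4$ |

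### What is new

1. **Failure probability.** It is $2^{-\Omega(n)}$. Guruswami and Smith asked for this in the additive case.
2. **Memory.** The channel has linear space, even for unique decoding.
3. **Access.** The channel may make several passes and read adaptively.
4. **List size.** It does not grow as the rate approaches capacity.

The rate is optimal by Shannon's converse, and unique decoding at positive rate is impossible for $p>1/4$ even against logarithmic space [GS].

For unique decoding, the space bound and the failure exponent are optimal up to the constant $\delta$. Indeed, a $(2n,n)$-channel can act as a worst-case adversary. Likewise, failure probability below $2^{-n}$ for every additive error would give each message an encoding that withstands all errors. Either would yield a code of distance greater than $2pn$, which the Elias–Bassalygo bound excludes at rates near $1-H(p)$.

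The theorem is incomparable with the known codes for polynomial-size circuits, which are Monte Carlo [GS, SS22] or assume hardness [SS16, SS24]. Our algorithms take polynomial time, whereas those of [KSS] are quasilinear, and our $\delta$ is very small. Explicit binary codes achieving list-decoding capacity against unrestricted channels are a separate open problem [KR], which we do not address.

### Outline and credits

The message is distributed over $\Theta(n)$ blocks of constant size. Each block is encoded and cut into packets. These are routed along an expander, as in [AEL], and then privately shuffled inside cells of constant size. The packets are long enough that the decoder can try every local arrangement at negligible cost in rate. It thus gets a short list for each block without knowing the shuffle. The blocks also carry secret shares of the shuffle and of hashes of their contents.

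We prove three facts: the channel cannot concentrate its errors on blocks, it cannot forge many hashes, and every false candidate is nearly orthogonal to the transmitted word.

Several ideas are borrowed:

- Private permutations come from [Lip], and the control/payload division from [GS].
- Sieving lists with hashes comes from [Gur, Lan], and algebraic-geometric secret sharing from [CC].
- Ruling out false candidates by their distance follows the "evasiveness" approach of [SS21].
- Cutting a program into decision trees, and grouping inputs by the trees that read them, are techniques from time–space lower bounds [BC, Ajt, BSSV].

## 2. Tools

Logarithms are to base 2. We use Hoeffding's inequality, the Gilbert–Varshamov bound, the Riemann–Roch theorem, polynomial-time linear programming, and the following three results.

**(T1) Expanders [LPS].** Let $d-1$ be a prime congruent to $1$ modulo $4$. There are polynomial-time constructible simple $d$-regular bipartite graphs with $N$ vertices per side, no 4-cycles, and normalized second singular value at most $\lambda=2/\sqrt d$. The available values of $N$ form an infinite sequence whose consecutive ratios tend to 1, by the prime number theorem for progressions.

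Let $f$ map one side of such a graph to $[0,1]$, with mean at most $\mu$. Let $\bar f$ be its neighbour average, a function on the other side. Then $\mathrm{Var}\,\bar f\le\lambda^2\mu$, so
$$|\{\bar f\ge\mu+\Delta\}|\le \lambda^2\mu N/\Delta^2. \tag{1}$$

**(T2) High-rate codes** (by concatenation [For]). For each $\varepsilon>0$ there is $\zeta>0$ such that, for all large lengths, some explicit binary code of rate at least $1-\varepsilon/4$ is uniquely decodable in polynomial time from a $\zeta$ fraction of errors.

**(T3) Function fields [GaS, SAKSD].** Fix a power of two $r\ge8$, and let $G=r^j$ with $j\ge1$. There is a function field over $\mathbb F_{r^2}$ of genus at most $G$, with a rational place $\infty$ and $(r-1)G$ further rational places. Let $\mathrm{RR}(\Delta)$ be the space of functions with no pole outside $\infty$ and pole order at most $\Delta$ there. For $\Delta<(r-1)G$, the values of a basis of $\mathrm{RR}(\Delta)$ at these places can be computed in time $\mathrm{poly}(G)$.

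**Lemma 1 (control code).** *For every $\gamma>0$ and integer $\Lambda\ge1$ there are $\beta>0$ and an integer $A$ with the following property. For each fixed integer $\nu$ and all large $N$, there is an explicit randomized encoding of $\nu N$-bit secrets by "control words" $c\in(\{0,1\}^{A\nu})^N$. The secret is efficiently computable from $c$, and:*

- **(C1)** *If a procedure adaptively reads at most $\beta N$ symbols of $c$, the distribution of its view does not depend on the secret.*
- **(C2)** *Distinct control words agree in at most $\gamma N$ coordinates.*
- **(C3)** *Given a list of at most $\Lambda$ symbols for each coordinate, only $O(1)$ control words miss at most $N/8$ lists. They can be found in polynomial time.*

*Proof.* Choose $r$ with $r-2>\max\{8/\gamma,\,2^{4\Lambda+4}\}$. Take the largest $G=r^j$ with $(r-1)G\le N$, so that $G>N/r^2$. Put $\beta=1/r^2$ and $N'=(r-2)G$.

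To share $G$ field elements, choose $f\in\mathrm{RR}(4G)$ uniformly subject to taking those values at the first $G$ places. Output its values at the other $N'$ places, repeated cyclically to length $N$.

By Riemann–Roch, evaluation of $\mathrm{RR}(4G)$ at any $2G$ places is surjective. Hence any $G$ output coordinates have a joint distribution independent of the secret. This gives (C1), because the probability of an adaptive transcript is the probability that specified coordinates take specified values.

Distinct functions agree at no more than $4G$ places, and each place is repeated at most $2N/N'$ times. This gives (C2). It also shows that linear algebra recovers $f$, and hence the secret.

For (C3), suppose $f$ misses at most $N/8$ lists. There are at least $N/(2N')$ complete repetitions, so $f$ misses at most $N'/4$ lists in one of them. We treat each repetition by interpolation, following [Sud]. Find $F_0,\dots,F_{4\Lambda}\in\mathrm{RR}(N'/2)$, not all zero, such that
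$$\sum_i F_i(\mathfrak p)\,z^{2^i}=0$$
for each of the $N'$ places $\mathfrak p$ and each $z$ in its list. They exist because $\dim\mathrm{RR}(N'/2)>N'/4$, so there are more than $\Lambda N'$ unknowns.

The function $\sum_iF_if^{2^i}$ has pole order at most $N'/2+2^{4\Lambda}\cdot4G<3N'/4$. It is therefore zero whenever $f$ meets $3N'/4$ lists. The equation $\sum_iF_if^{2^i}=0$ has at most $2^{4\Lambda}$ solutions in the function field. On $\mathrm{RR}(4G)$ it is equivalent to vanishing at all $N'$ places, which is an $\mathbb F_2$-linear system in $f$. So its solutions can be enumerated efficiently.

Finally, run $r^2\nu$ independent copies in parallel, and put $A=2r^2\log r$. All three properties persist. For (C3), take the product of the lists obtained for the copies and discard invalid words. ∎

## 3. The code

We write transmitted bits as $\pm1$. The symbol $\odot$ denotes coordinatewise product and $\langle\cdot,\cdot\rangle$ the usual inner product. Put $\kappa=1-2p$.

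We may assume $\varepsilon<1-H(p)$. For now, $p$ is rational and $n$ has the special form given below. Section 6 removes these two restrictions.

### 3.1 Constants

Take $\zeta$ from (T2). Choose the following constants in order, with $\gamma,\eta,\alpha$ reciprocals of integers.

1. Choose $\gamma\le\min\{1/100,\zeta/3,\kappa/6\}$ so small that $H(p+2\gamma)-H(p)+3\gamma^3\le\varepsilon/8$ and
$$2\kappa>1+5\gamma\ \text{ if }p<\tfrac14,\qquad (L+1)\kappa^2>1+5\gamma L\ \text{ if }p\ge\tfrac14. \tag{2}$$
2. Choose $\eta<1/2$ with $H(\eta)<\gamma^3$. Put $\theta=\gamma^2/(10k)$.
3. Choose $d$ as in (T1) with $\lambda^2=4/d\le\min\{\theta^2/4,\ \theta\eta^3/288\}$. Put $\Lambda=\lceil16d/\varepsilon\rceil$, and take $\beta,A$ from Lemma 1.
4. Choose $\alpha$ with $\alpha/\eta\le\min\{\beta,\theta/2,\eta/36\}$.
5. Choose an integer $W$ with $\log d\le\gamma^3W$ and $A(d^2+2)\le\varepsilon dW/4$.
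6. Choose a sufficiently large integer $B$ for which $\eta B$ and $\alpha B$ are integers.

Put $D=dB$, $\ell=DW$ and $n=\ell N$, where $N\to\infty$ through the sizes in (T1). Asymptotic notation may depend on these constants, but never on the message or the channel.

### 3.2 Blocks, cells and layouts

Call the left vertices of the expander *blocks* and the right vertices *groups*. Partition the $n$ positions into sets $V_v$ of size $\ell$, one for each group $v$. Divide each $V_v$ into $B$ *cells*, and each cell into $d$ *slots* of $W$ positions. A *packet* is a string of $W$ bits.

The *window* of block $b$ is the sequence, in a fixed order, of the $D$ cells in its adjacent groups. Given the contents of a window, a *transversal* is a word of length $\ell$ formed by choosing one slot from each cell. There are $d^D\le2^{\gamma^3\ell}$ choices.

A *layout* $\pi$ specifies, in every cell, a bijection from the $d$ adjacent blocks to the $d$ slots. It can be described with $d^2BN$ bits. Let $\Pi_b$ be the set of $\ell$ positions it gives to block $b$. These sets partition $[n]$. For a set $Z$ of blocks, write $\Pi_Z=\bigcup_{b\in Z}\Pi_b$.

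A *symbol* is a pair consisting of a *payload part* of $\ell_1=\lfloor(1-H(p)-\varepsilon/2)\ell\rfloor$ bits and a *control part* of $AB(d^2+2)$ bits. The set $\Sigma$ of symbols satisfies
$$|\Sigma|\le2^{(1-H(p)-\varepsilon/4)\ell}.$$
We regard a payload part as a polynomial of degree less than $dW$ over $\mathbb F_{2^B}$.

### 3.3 The inner code

We view words of length $\ell$ as sequences of $D$ packets.

**Lemma 2.** *There are a set $U$ of "masks", with $|U|\le2^{2\gamma^3\ell}$, and a map $C:\Sigma\times U\to\{\pm1\}^\ell$ such that:*

- **(I1)** *For each $s$ and uniform $u$, any $\eta\ell$ bits of $C(s,u)$ are independent and uniform.*
- **(I2)** *For any contents of a window, at most $\Lambda$ symbols $s$ satisfy $\langle C(s,u),z\rangle\ge(\kappa-4\gamma)\ell$ for some $u$ and some transversal $z$.*
- **(I3)** *For all $s\ne s'$ and $e\in\{\pm1\}^\ell$, all but a $\gamma/2$ fraction of $u\in U$ satisfy*
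$$\sum_{j\in J}C(s',u')_j\,C(s,u)_j\,e_j\le\gamma\ell/2$$
*simultaneously for every $u'\in U$ and every union $J$ of packets.*

*Proof.* By the Gilbert–Varshamov bound, there is a binary linear code $M\subseteq\{\pm1\}^\ell$ of size at most $2^{\gamma^3\ell}$ and dual distance greater than $\eta\ell$. Put $U=[\ell]\times M$ and
$$C(s,(i,w))=g_{s,i}\odot w,$$
where the $g_{s,i}$ are independent uniform words. Property (I1) always holds.

For (I2), fix the contents of the window. The events in question are independent for different $s$. Their probabilities sum to at most
$$|\Sigma|\cdot2^{3\gamma^3\ell}\cdot2^{-(1-H(p+2\gamma))\ell}\le2^{-\varepsilon\ell/8}.$$
So at least $\Lambda$ of them occur with probability at most $2^{-\varepsilon\Lambda\ell/8}\le2^{-2d\ell}$. There are only $2^{d\ell}$ possible contents.

For (I3), fix $s,s',e$ and all the words $g_{s',i'}$. Call $i$ bad if the inequality fails for $u=(i,w)$ and some $w,u',J$. These events are independent. By Hoeffding, each has probability at most
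$$2^{4\gamma^3\ell}\exp(-\gamma^2\ell/8)\le2^{-\gamma^2\ell/8}.$$
Thus at least $\gamma\ell/2$ indices are bad with probability at most $2^{\ell-\gamma^3\ell^2/16}$. There are at most $2^{3\ell}$ triples $(s,s',e)$.

For large $B$, both properties hold with positive probability. ∎

The map $C$ has constant size, so exhaustive search finds it.

### 3.4 Encoding

1. Encode $m$ with the code (T2) of length $\ell_1N$. Cut the result into payload parts $P_1,\dots,P_N$.
2. Choose a uniform layout $\pi$ and independent uniform hash keys $h_b\in\mathbb F_{2^B}$.
3. Encode the secret $\big(\pi,(h_b,P_b(h_b))_{b}\big)$ by a control word $c$, using Lemma 1 with $\nu=B(d^2+2)$. Put $a_b=(P_b,c_b)$.
4. Choose independent uniform masks $u_b\in U$. Write $C(a_b,u_b)$ on $\Pi_b$, with its $i$th packet in the $i$th cell of the window. The result is $x$.

Layouts can be drawn by rejection sampling. Stopping this after polynomially many steps changes probabilities by less than $2^{-n}$.

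The rate is at least $(1-\varepsilon/4)\ell_1/\ell\ge1-H(p)-\varepsilon$.

An *outer word* $a'\in\Sigma^N$ is any codeword of (T2) paired with any control word whose secret contains a valid layout. It determines a message and a layout. Let $\mathcal X(a')$ be the set of words that step 4 can produce from $a'$, using that layout.

For $s\in\Sigma$ and $y\in\{\pm1\}^n$, define
$$\mathrm{cor}_b(s,y)=\frac1\ell\max_{u,z}\langle C(s,u),z\rangle,$$
where $z$ ranges over the transversals of the window of $b$ in $y$.

**Lemma 3.** *Fix the outer word $a$, a word $e\in\{\pm1\}^n$, a block $b$ and a symbol $s\ne a_b$. Over the choice of masks,*
$$\Pr[\mathrm{cor}_b(s,x\odot e)>\gamma]\le\gamma.$$

*Proof.* Split each inner product $\langle C(s,u'),z\rangle$ into the slots belonging to $b$ and the other slots. By (I3), except with probability $\gamma/2$, the first part is at most $\gamma\ell/2$ for all transversals and all $u'$.

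The graph has no 4-cycles, so any other block supplies at most $\ell/d\le\eta\ell$ bits of the window. By (I1), the bits in the second part are independent and uniform. That part exceeds $\gamma\ell/2$ for some transversal and some $u'$ with probability at most $2^{3\gamma^3\ell}\exp(-\gamma^2\ell/8)\le\gamma/2$. ∎

### 3.5 Decoding

Define the *local lists*
$$\mathcal L_b(y)=\{s:\mathrm{cor}_b(s,y)\ge\kappa-4\gamma\}.$$
Each has at most $\Lambda$ elements and depends only on the window of $b$.

A control word $c'$ specifies a hash key and a hash value for every block. Let $\widehat P_b(c',y)$ be the lexicographically first payload part in $\mathcal L_b(y)$ that takes this value at this key. If there is none, let it be zero.

For $j\in\{2,3\}$, let $\mathcal F_j(y)$ consist of the outer words $(P',c')$ such that:

- for all but $j\gamma N$ blocks, $c'_b$ is the control part of a symbol in $\mathcal L_b(y)$;
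- for all but $j\gamma N$ blocks, $P'_b=\widehat P_b(c',y)$.

Since $3\gamma\le\min\{1/8,\zeta\}$, properties (C3) and (T2) give the first of the following facts. The second is immediate from the definition.

- **(F1)** $\mathcal F_j(y)$ has size $O(1)$ and is computable in polynomial time. Its members have distinct control words.
- **(F2)** If the local lists of $y$ and $\tilde y$ differ in at most $\gamma N$ blocks, then $\mathcal F_2(y)\subseteq\mathcal F_3(\tilde y)$.

**The decoder** computes $\mathcal F_2(y)$. It outputs the message of each $a'\in\mathcal F_2(y)$ that has a *witness*. A witness is a point $z$ in the convex hull of $\mathcal X(a')$ such that
$$\langle z,y\rangle\ge\kappa n,\qquad \langle z,x''\rangle\le5\gamma n\quad\text{for all }a''\in\mathcal F_2(y)\setminus\{a'\},\ x''\in\mathcal X(a''). \tag{3}$$

Finding a witness is a linear program of polynomial size. The set $\mathcal X(a')$ is a product over blocks, so $z$ is described by one distribution on $U$ per block. Similarly, $\max_{x''\in\mathcal X(a'')}\langle z,x''\rangle$ is a sum of $N$ maxima, each over $|U|$ linear forms.

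**Lemma 4.** *The decoder outputs at most $L$ messages.*

*Proof.* Witnesses lie in $[-1,1]^n$, and witnesses of distinct candidates have inner product at most $5\gamma n$.

Suppose $p<1/4$ and there are two, $z$ and $z'$. Since $|z_j+z'_j|\le1+z_jz'_j$, we get
$$2\kappa n\le\langle z+z',y\rangle\le(1+5\gamma)n.$$

Suppose $p\ge1/4$ and there are $L+1$. Cauchy–Schwarz, applied to their sum and $y$, gives
$$(L+1)^2\kappa^2\le(L+1)(1+5\gamma L).$$
Both conclusions contradict (2). ∎

## 4. The errors are spread evenly

Fix the message from now on. A *tree* is an adaptive decision tree that queries bits of $x$ and marks some of the positions it queries. Any interval of steps of a channel, started in a fixed state, is a tree.

For a set $Z$ of blocks, let $d_Z(v)$ be the number of neighbours of group $v$ in $Z$.

**Lemma 5.** *Fix a tree of depth at most $\alpha n$, and let $E$ be the set it marks. Except with probability $2^{-N}$, every set $Z$ of blocks satisfies*
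$$|E\cap\Pi_Z|\le\sum_v\frac{d_Z(v)}d\,|E\cap V_v|+5\theta\alpha n. \tag{4}$$

*Proof.* Assume no query is repeated, and fix the hash keys. Say that a block becomes *exposed* when $\eta\ell$ of its bits have been read. At most $\alpha N/\eta\le\beta N$ blocks become exposed.

**Step 1: removing the control word.** Given $\pi$ and $c$, property (I1) lets us generate the answers as follows. A query in an unexposed block receives a fair coin. When $b$ becomes exposed, sample $u_b$ uniformly among the masks consistent with its $\eta\ell$ answers. Answer later queries in $b$ from $C(a_b,u_b)$.

This process reads $c$ only at exposed blocks. By (C1), replacing $c$ with an independent encoding of a dummy secret does not change the joint law of $\pi$ and the answers. Whether (4) holds depends only on these. We may therefore assume that the symbols $a_b$ are fixed and that $\pi$ is uniform.

**Step 2: fixing the exposure schedule.** For each exposure, record its step and the index in $[d]$ of the exposed block among the neighbours of the group just queried. Call this record the *schedule*. It has at most $\alpha N/\eta\le N$ entries, so the number of possible schedules is at most
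$$\sum_{i\le N}\binom{dn}{i}\le(3d\ell)^N.$$

For each possible schedule $\sigma$, define a process $\mathcal P_\sigma$ that draws a uniform layout and follows $\sigma$ blindly. After each step listed in $\sigma$, it *reveals* the indicated block $b$ by looking up $\Pi_b$. It aborts if $b$ was already revealed, or if $\Pi_b$ does not contain exactly $\eta\ell$ queried positions. Otherwise it samples $u_b$ as above. Queries in revealed blocks are answered from their inner codewords. All other queries receive fair coins.

Every outcome of the true process that has schedule $\sigma$ occurs in $\mathcal P_\sigma$ with the same probability. Hence
$$\Pr[(4)\text{ fails}]\le\sum_\sigma\Pr_{\mathcal P_\sigma}[\text{no abort, and (4) fails}]. \tag{5}$$

The process $\mathcal P_\sigma$ learns about $\pi$ only through the revealed sets $\Pi_b$. Conditioned on its history, the unrevealed neighbours of each cell are therefore matched uniformly to the remaining slots, independently across cells.

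**Step 3: two unlikely events in $\mathcal P_\sigma$.** Just before a new block $b$ is revealed, let $X_b$ be the number of queried positions in $\Pi_b$. Given the history, this is a sum of $D$ independent variables in $[0,W]$. Call $b$ *lucky* if $X_b$ exceeds its conditional mean by more than $\eta\ell/4$. This has conditional probability at most $\exp(-\eta^2D/8)$. Thus at least $\theta\alpha N/2$ blocks are lucky with probability at most
$$2^N\exp(-\eta^2\theta\alpha DN/16). \tag{6}$$

Let $R$ be the final set of revealed blocks. Given the complete history and a set $Z$, the quantity $|E\cap\Pi_{Z\setminus R}|$ is a sum of $BN$ independent variables in $[0,dW]$, one per cell. The probability that it exceeds its conditional mean by more than $\theta\alpha n$ for some $Z$ is at most
$$2^N\exp(-2\theta^2\alpha^2BN). \tag{7}$$

The exponents in (6) and (7) grow linearly with $B$, while $\log(3d\ell)$ grows logarithmically. For large $B$, the sum of (6) and (7) over all schedules is at most $2^{-N}$. By (5), it remains to prove (4) for a run that does not abort and in which neither event occurs.

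**Step 4: few blocks are revealed.** Call a group *crowded* if $d_R(v)>\theta d$. We know that $|R|/N\le\alpha/\eta\le\theta/2$. By (1), the number of crowded groups is at most
$$4\lambda^2|R|/\theta^2\le|R|. \tag{8}$$

Let $Y$ consist of the crowded groups and the groups in which more than $\eta\ell/8$ positions are eventually queried. Then $|Y|/N\le9\alpha/\eta\le\eta/4$.

Consider a revealed block $b$ that is not lucky. Since $X_b=\eta\ell$, its conditional mean was at least $3\eta\ell/4$. A neighbouring group outside $Y$ contributes at most $(\eta\ell/8)(2/d)$ to that mean, because each of its positions belongs to $\Pi_b$ with conditional probability at most $1/((1-\theta)d)$. A group in $Y$ contributes at most $\ell/d$. So at least $\eta d/2$ neighbours of $b$ lie in $Y$.

By (1), at most $144\lambda^2\alpha N/\eta^3\le\theta\alpha N/2$ blocks have this property. Adding the lucky blocks gives $|R|\le\theta\alpha N$.

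**Step 5: conclusion.** The revealed blocks contain at most $\theta\alpha n$ positions. By (8), so do the crowded groups. A position in an uncrowded group $v$ belongs to $\Pi_{Z\setminus R}$ with conditional probability at most
$$\frac{d_Z(v)}{(1-\theta)d}\le\frac{d_Z(v)}d+2\theta.$$
As $|E|\le\alpha n$, the conditional mean of $|E\cap\Pi_{Z\setminus R}|$ is at most the sum in (4) plus $3\theta\alpha n$. The deviation from the mean adds at most $\theta\alpha n$, and the revealed blocks add at most $\theta\alpha n$. This proves (4). ∎

**Corollary 6.** *Fix a $(kn,S)$-channel. Except with probability $(k/\alpha)2^{S-N}$, if its run is $p$-bounded then $a_b\in\mathcal L_b(y)$ for all but $\gamma N$ blocks.*

*Proof.* Cut the program into $k/\alpha$ stages of at most $\alpha n$ steps. Apply Lemma 5 to every stage and every starting state.

In a $p$-bounded run, the stages mark disjoint sets. Let $E$ be their union, and put $f(v)=|E\cap V_v|/\ell$. Summing (4) over the stages gives, for every $Z$,
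$$|E\cap\Pi_Z|\le\ell\sum_{b\in Z}\bar f(b)+\gamma^2n/2.$$
Take $Z=\{b:|E\cap\Pi_b|>(\bar f(b)+\gamma)\ell\}$. Then $|Z|\le\gamma N/2$.

The mean of $f$ is at most $p$, so by (1) at most $\gamma N/2$ blocks have $\bar f(b)\ge p+\gamma$. Every remaining block has at most $(p+2\gamma)\ell$ errors, and hence $a_b\in\mathcal L_b(y)$. ∎

## 5. Hashes and false candidates

We now cut the program into much shorter stages. Put $t=\lceil kd^2\ell/\gamma\rceil$. Choose a constant $\alpha'>0$ with
$$d\ell(t+d^2)\alpha'\le\min\{\beta,\gamma\}, \tag{9}$$
and put $K=\lceil2k/\alpha'\rceil$.

A *forest* is a $K$-tuple of trees, each of depth at most $\alpha'n$, whose depths sum to at most $kn$. All its trees run on the same $x$. For $I\subseteq[K]$, let $y^I$ be obtained from $x$ by flipping the union of the sets marked by the trees in $I$. In this section we fix a forest and write $y=y^{[K]}$.

Let $\mathcal N(b)$ be the set of blocks that share a group with $b$, including $b$ itself. It has at most $d^2$ elements. By greedy colouring, partition the blocks into a constant number $q$ of *classes* such that:

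- each class has at most $\alpha'N$ blocks;
- within a class, the sets $\mathcal N(b)$ are disjoint.

We pass from small sets of trees to the whole forest by inclusion–exclusion. For a real function $\phi$ on the subsets of $[K]$, put
$$\mathcal M\phi=\sum_{|I|\le t}\ \sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\phi(I').$$
Let $\xi=\gamma/(2q\,3^K)$. We need three facts.

- **(M1)** If $\phi(I)$ depends only on $I\cap\tau$, where $|\tau|\le t$, then $\mathcal M\phi=\phi([K])$. Indeed, the inner sum vanishes unless $I\subseteq\tau$, and Möbius inversion applies.
- **(M2)** If $\phi(I)=\mathbf 1[\tau\subseteq I]$, then $\mathcal M\phi=\mathbf 1[|\tau|\le t]$. For $|\tau|\le t$ this is (M1). Otherwise every term is zero.
- **(M3)** If $|\sum_{b\in Q}\phi_b(I)|\le\xi N$ for every class $Q$ and every $|I|\le t$, then $|\sum_b\mathcal M\phi_b|\le\gamma N/2$. This holds because $\mathcal M$ has at most $3^K$ terms.

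Say that block $b$ has a *forgery* in a word $y'$ if $\mathcal L_b(y')$ contains a payload part $P\ne P_b$ with $P(h_b)=P_b(h_b)$.

**Lemma 7.** *Except with probability $2^{-\Omega(N)}$, if no position is marked by two trees then at most $\gamma N$ blocks have a forgery in $y$.*

*Proof.* Fix the layout and the masks. Each bit of $x$ is then a function of one control symbol.

Let $\chi_b(I)$ indicate that $b$ has a forgery in $y^I$. Let $\bar\chi_b(I)$ be the fraction of keys in $\mathbb F_{2^B}$ that would give a forgery with the list $\mathcal L_b(y^I)$ held fixed. Distinct payload parts agree at fewer than $dW$ points, so
$$\bar\chi_b(I)\le\Lambda dW2^{-B}\le\gamma/2.$$
Put $\phi_b=\chi_b-\bar\chi_b$.

Fix a class $Q$ and a set $I$ with $|I|\le t$. The lists $\mathcal L_b(y^I)$ for $b\in Q$ can be computed by running the trees in $I$ and reading the windows of $Q$. By (9), this reads at most $(t+d)\alpha'n\le\beta N$ bits. By (C1), these lists are jointly independent of the hash keys.

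Given the lists, the variables $\phi_b(I)$ for $b\in Q$ are therefore independent centred indicators. By Hoeffding,
$$\Big|\sum_{b\in Q}\phi_b(I)\Big|\le\xi N$$
except with probability $2\exp(-2\xi^2N)$. Take a union bound over the constantly many pairs $(Q,I)$.

Now $\phi_b(I)$ depends only on those trees in $I$ that mark a position in the window of $b$. If no position is marked by two trees, at most $d\ell\le t$ trees do so. Facts (M1) and (M3) give $\sum_b\phi_b([K])\le\gamma N/2$. Hence $\sum_b\chi_b([K])\le\gamma N$. ∎

The next lemma rests on (F2). Discarding a few trees and a few masks does not lose any candidate, so the candidates cannot adapt to those masks.

**Lemma 8.** *Fix $e\in\{\pm1\}^n$. Except with probability $2^{-\Omega(N)}$, every $a'\in\mathcal F_2(y)$ whose control word differs from $c$ satisfies*
$$\langle x\odot e,x'\rangle\le5\gamma n\qquad\text{for all }x'\in\mathcal X(a').$$

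*Proof.* Fix the transmitted outer word $a$, so that only the masks are random. For $s\in\Sigma$, put
$$\rho_b(s)=\mathbf 1[s\ne a_b\text{ and }\mathrm{cor}_b(s,x\odot e)>\gamma],\qquad \psi_b(s)=\rho_b(s)-\mathbb E\rho_b(s).$$
These depend only on the masks of the blocks in $\mathcal N(b)$. Lemma 3 gives $\mathbb E\rho_b(s)\le\gamma$ for each fixed $s$.

Let $\tau(b)$ be the random set of trees that query a position in $\Pi_{\mathcal N(b)}$. Each query contributes to at most $d^2$ of these sets. Thus $\sum_b|\tau(b)|\le kd^2\ell N$, and at most $\gamma N$ blocks have $|\tau(b)|>t$.

Fix a class $Q$ and a set $I$ with $|I|\le t$. First disclose all masks outside $\bigcup_{b\in Q}\mathcal N(b)$. Then run the trees *outside* $I$. Whenever one of them queries $\Pi_{\mathcal N(b)}$ for some $b\in Q$, disclose all masks in $\mathcal N(b)$.

At the end, the undisclosed masks are exactly those in the disjoint sets $\mathcal N(b)$ for $b$ in
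$$J=\{b\in Q:\tau(b)\subseteq I\}.$$
Conditioned on everything disclosed, $J$ is fixed and these masks are independent and uniform.

Form $\tilde y$ by encoding with a default value for each undisclosed mask, and then flipping the positions marked by the trees outside $I$ in the runs just made. This word is determined by the disclosed information. It differs from $y$ in at most $(t+d^2)\alpha'n$ positions. Each position lies in $d$ windows, so (9) and (F2) give
$$\mathcal F_2(y)\subseteq\mathcal F_3(\tilde y).$$

The set $\mathcal F_3(\tilde y)$ has size $O(1)$ and is fixed by the conditioning. For each of its members $a'$, the variables $\psi_b(a'_b)$ for $b\in J$ are independent centred indicators. Hence, except with probability $O(\exp(-2\xi^2N))$,
$$\Big|\sum_{b\in Q}\mathbf 1[\tau(b)\subseteq I]\,\psi_b(a'_b)\Big|\le\xi N\qquad\text{for every }a'\in\mathcal F_2(y).$$

Take a union bound over $(Q,I)$. By (M2) and (M3), every $a'\in\mathcal F_2(y)$ then satisfies
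$$\sum_{b:\,|\tau(b)|\le t}\psi_b(a'_b)\le\gamma N/2.$$
Adding back the expectations and the blocks with $|\tau(b)|>t$ gives $\sum_b\rho_b(a'_b)\le3\gamma N$.

Suppose the control word of $a'$ differs from $c$. By (C2), $a'_b=a_b$ for at most $\gamma N$ blocks. So $\mathrm{cor}_b(a'_b,x\odot e)\le\gamma$ for all but $4\gamma N$ blocks. The layout of $a'$ partitions the positions into transversals, one per block. Therefore, for every $x'\in\mathcal X(a')$,
$$\langle x\odot e,x'\rangle\le\ell\sum_b\mathrm{cor}_b(a'_b,x\odot e)\le5\gamma n.\qquad ∎$$

## 6. Proof of the theorem

The rate, running time and list size were established in Section 3.

**Part (a).** Cut a $(kn,\delta n)$-channel into $K$ stages of at most $\alpha'n$ steps. Each choice of starting states for the stages defines a forest. There are at most $2^{K\delta n}$ such forests, and on every input the run of the channel coincides with that of one of them.

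Apply Lemma 7, and Lemma 8 with $e$ the all-ones word, to all these forests. Apply Corollary 6 to the channel. The total exceptional probability is at most
$$2^{K\delta n}\,2^{-\Omega(N)}+(k/\alpha)\,2^{\delta n-N}.$$
Since $n=\ell N$, this is at most $2^{-2\delta n}$ for a small enough constant $\delta>0$ and large $n$.

Suppose no exceptional event occurs and the run is $p$-bounded. If $a_b\in\mathcal L_b(y)$ and $b$ has no forgery, then $\widehat P_b(c,y)=P_b$. Corollary 6 and Lemma 7 thus give $a\in\mathcal F_2(y)$.

By (F1), every other member of $\mathcal F_2(y)$ has a different control word. Lemma 8 and the inequality $\langle x,y\rangle\ge\kappa n$ show that $z=x$ satisfies (3). So the decoder outputs $m$.

**Part (b).** A fixed error pattern is an $(n,0)$-channel, so the argument above shows that $m$ is output. Write $y=x\odot e$, and apply Lemma 8 once more with this $e$. Except with probability $2^{-\Omega(N)}$, every other candidate $a'$ has
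$$\langle y,z\rangle\le5\gamma n<\kappa n$$
throughout the convex hull of $\mathcal X(a')$. It therefore has no witness.

**General $p$ and $n$.** Choose a rational $p'>p$ close enough to $p$ that $L$ is unchanged and $H(p')\le H(p)+\varepsilon/3$. Use the construction with parameters $(p',\varepsilon/3,k+1)$ at the largest available length $n'\le n$. By (T1), $n'=(1-o(1))n$. Pad the codeword with fixed bits, which the decoder ignores.

For large $n$, a $p$-bounded run of at most $kn$ steps induces a $p'$-bounded run of at most $(k+1)n'$ steps on the unpadded word. The rate is at least $1-H(p)-\varepsilon$. Decreasing $\delta$ completes the proof. ∎
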